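\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\DHJ}{DHJ}
\DeclareMathOperator{\MDHJ}{MDHJ}
\DeclareMathOperator{\HJ}{HJ}

\begin{document}

\title[New bounds for density Hales--Jewett]{New bounds for the density Hales--Jewett theorem on three and four letters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The density Hales--Jewett theorem states that a subset of $\{1,\dots,k\}^n$ of density $\delta$ contains a combinatorial line once $n$ is large enough. For $k=3$, Polymath's proof needs $n$ to be a tower of height $O(1/\delta^2)$. Bhangale, Khot, Liu and Minzer reduced this to a fourfold exponential of a power of $1/\delta$. We give a self-contained proof that $n\geq\exp\exp(C\log^5(2/\delta))$ is enough. Thus a line-free subset of $\{1,2,3\}^n$ has density at most $2\exp(-c(\log\log n)^{1/5})$. The argument also finds $d$-dimensional subspaces, with a bound whose height does not depend on $d$. From this we deduce a bound for $k=4$ that is a single tower.
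\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of our main results}

This paper concerns the bounds in the density Hales--Jewett theorem. Write $[k]=\{1,\dots,k\}$. Choose disjoint non-empty sets $W_1,\dots,W_d\subset[n]$, and a value in $[k]$ for each remaining coordinate. The points of $[k]^n$ that take those values and are constant on each $W_i$ form a \emph{$d$-dimensional subspace} with \emph{wildcard sets} $W_i$. A \emph{combinatorial line} is a subspace of dimension $1$. Furstenberg and Katznelson \cite{FK} proved that every subset of $[k]^n$ of density at least $\delta$ contains a $d$-dimensional subspace when $n$ is large enough. We denote the threshold by $\MDHJ(k,d,\delta)$, and by $\DHJ(k,\delta)$ when $d=1$.

The first explicit bounds are due to Polymath \cite{Pol}. Let $T$ be the tower function, given by $T(1)=2$ and $T(m+1)=2^{T(m)}$. They proved that $\DHJ(3,\delta)\leq T(O(1/\delta^2))$, and gave bounds of Ackermann type for $k\geq4$. The best bound until now for three letters is that of Bhangale, Khot, Liu and Minzer \cite{BKLM}, who showed that a line-free subset of $[3]^n$ has density $O((\log\log\log\log n)^{-c})$. Our main result is the following. Throughout the paper, $L=\log(2/\delta)$, and $C$ and $c$ are positive absolute constants.

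\begin{theorem}\label{main}
For $0<\delta\leq1$ we have $\DHJ(3,\delta)\leq\exp\exp(CL^5)$. Consequently, for $n\geq3$, a subset of $[3]^n$ with no combinatorial line has density at most $2\exp(-c(\log\log n)^{1/5})$.
\end{theorem}

This is new even for colourings. Let $\HJ(3,r)$ be the least $n$ for which every $r$-colouring of $[3]^n$ has a monochromatic line. The known upper bounds, due to Conlon \cite{Con} and Mouhib \cite{Mou}, are doubly exponential in $r$, and it is recorded in \cite{Mou} as an open problem to do better. Applying Theorem \ref{main} to the largest colour class gives $\HJ(3,r)\leq\exp\exp(C\log^5(2r))$.

The usual way of passing from lines to subspaces \cite[Proposition 1.7]{Pol} produces a tower whose height grows with $d$. Our method avoids this.

\begin{theorem}\label{multi}
For $0<\delta\leq1$ and $d\geq1$ we have $\MDHJ(3,d,\delta)\leq\exp\exp\big((CL)^{5\cdot2^{d-1}}\big)$.
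\end{theorem}

Combining Theorem \ref{multi} with Polymath's inductive step gives the next result.

\begin{theorem}\label{four}
For $0<\delta\leq1$ we have $\DHJ(4,\delta)\leq T(\lceil\exp\exp\exp(CL^5)\rceil)$.
\end{theorem}

The bound stated in \cite{Pol} for $k=4$ is one level higher in the Ackermann hierarchy. A recent preprint of Shelah \cite{She} announces a primitive recursive bound for all $k$. There each new letter costs a further application of the tower function, so that for $k=4$ the height of the tower is itself of tower type.

The best lower bound for $\DHJ(3,\delta)$ has the form $\exp(c\log^2(1/\delta))$ \cite{Pol2}, and one would most like to have a quasipolynomial upper bound $\exp(L^{O(1)})$. We fall short of that by one exponential, for reasons given in \S\ref{limits}. We claim nothing new for $k\geq5$.

\subsection{The origins of the argument}

Insensitive sets, and the device of changing the measure on a small random set of coordinates, come from \cite{Pol}. The idea of increasing the density of a set relative to a structured container is Shkredov's \cite{Shk}, and it was first applied to combinatorial lines in \cite{BKLM}. Containers made from three sets were used by Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS} in their quasipolynomial bound for corners. Section \ref{triangles} is a variant of their relative sifting argument. That in turn builds on Kelley and Meka \cite{KM}, on Kelley, Lovett and Meka \cite{KLM}, and on the densification method of Conlon, Fox and Zhao \cite{CFZ}. Our use of the minimax theorem is modelled on the proofs of the dense model theorem in \cite{Gow,RTTV}.

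There are two main new ingredients. One is an almost-periodicity result, Proposition \ref{periodic}, which has a short spectral proof and takes the place of the inverse theorems used in \cite{BKLM}. The other is an extremal choice of container, which makes the container pseudorandom without a separate regularization procedure.

\subsection{Notation}

We identify a set with its characteristic function and a $d$-dimensional subspace with $[k]^d$. The uniform measure on a subspace $V$ is $\mu_V$. We write $\mu(g)$ for the mean of $g$ under a probability measure $\mu$, and $\mu(g\mid\cdot)$ for conditional means. Two measures are \emph{within $\lambda$} of each other if their total variation distance is at most $\lambda$.

For $x\in[3]^n$ let $X_j=X_j(x)=\{i:x_i=j\}$. A \emph{$j$-function} is a function that depends only on $X_j$, and we often regard it as a function of that set. The $j$-functions on a subspace are precisely the restrictions of the $j$-functions on $[3]^n$.

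A \emph{kernel} is a real function $\Psi$ on a product of two finite sets. Let $\|\cdot\|_*$ be the norm whose unit ball is the convex hull of the kernels $(g\otimes h)(x,y)=g(x)h(y)$ with $|g|,|h|\leq1$. Then $\|\Psi\|_\infty\leq\|\Psi\|_*$, and $\|\Psi\Psi'\|_*\leq\|\Psi\|_*\|\Psi'\|_*$ for pointwise products.

\section{A sketch of the proof}

\subsection{Lines as triangles}

Set aside a small random set $J$ of coordinates and fix all the others. Given small disjoint sets $u_1,u_2,u_3\subset J$, consider the line that takes the value $j$ on $u_j$ and has the rest of $J$ as its wildcard set. Its third point does not depend on $u_3$, and likewise for the other two points. So a set $A\subset[3]^n$ defines three bipartite graphs on the small subsets of $J$, and their triangles are lines in $A$. We call the three families of points \emph{faces}. By \cite{KLM}, three dense graphs of this kind have a triangle unless one of them is noticeably denser on some large rectangle.

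\subsection{Keeping the rectangle}

A rectangle on the third face is the product of a $1$-function and a $2$-function. Polymath's proof partitions such a set into subspaces, and doing that repeatedly is what produces the tower. We instead keep the rectangle. All three faces can contribute one, so we consider products $F=f_1f_2f_3$ of a $1$-function, a $2$-function and a $3$-function. We choose a subspace and a product that nearly maximize
\[
\frac{\mu(AF)}{\mu(F)^{1-4\eta}\mu(f_1)^\eta\mu(f_2)^\eta\mu(f_3)^\eta},
\]
where $\eta$ is about $1/L$. The denominator is a strictly concave function of the four means. It follows that, whenever the space is covered evenly by large subspaces, each of the four means is almost the same on most of them.

\subsection{The remaining factor}

On the third face, $f_1$ and $f_2$ merely put weights on the vertices. But $f_3$ is a function of $u_1\cup u_2$, and we must show that it does not correlate with rectangles. Such a correlation is the inner product of $f_3$ with a conditional mean that resembles a convolution. We show that every such convolution is almost constant on the members of an even cover by subspaces whose dimension is a power of $n$. Since $f_3$ has almost the same mean on most of these subspaces, there is no correlation. A relative version of the triangle theorem then finishes the proof.

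\section{Changing the measure on a few coordinates}

By a \emph{product measure} on $\Sigma^n$ we mean one whose coordinates are independent, each taking the value $j$ with the same probability $p_j$. Its \emph{width} is $n\min_jp_j$. The following lemma is close to \cite[Lemma 6.3]{Pol} and to the inequality of \cite{DKT}.

\begin{lemma}\label{plant}
Let $\mu$ be a product measure on $\Sigma^n$ of width at least $D$, let $w\in\Sigma^m$ with $m\leq n/2$, and let $\iota:[m]\to[n]$ be a uniformly random injection. If $g$ maps $\Sigma^n$ into the unit ball of a Euclidean space, then
\[
\E_\iota\|\mu(g\mid x\circ\iota=w)-\mu(g)\|\leq2m/\sqrt D.
\]
In particular, suppose that we sample from $\mu$ and then overwrite $m$ random coordinates by an independent word with any distribution. Then the result is within $2m/\sqrt D$ of $\mu$.
\end{lemma}

\begin{proof}
For a letter $j$, the functions $\phi_i=1_{x_i=j}/p_j-1$ are orthogonal and have squared norm at most $n/D$. Also $\mu(g\mid x_i=j)-\mu(g)=\mu(g\phi_i)$. Bessel's inequality gives $\E_i\|\mu(g\phi_i)\|\leq D^{-1/2}$. Now condition on the $m$ coordinates one at a time. At each step the remaining coordinates carry a product measure of width at least $D/2$.
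\end{proof}

A \emph{pool} with integer parameter $t\geq2$ is a set $J$ of size $t^3$, together with the measure $\pi$ on $2^J$ that includes each element independently with probability $t^{-2}$. Two independent samples from $\pi$ are disjoint with probability at least $1-1/t$.

The \emph{$j$th face measure} on $[3]^J$ is the product measure that gives probability $t^{-2}$ to each of the two letters other than $j$. It has width $t$. Under the third face measure, each of $X_1$ and $X_2$ has distribution $\pi$. Comparing one coordinate at a time shows that
\begin{equation}\label{indep}
\text{the distribution of $(X_1,X_2)$ is within $2/t$ of $\pi\times\pi$.}
\end{equation}

Call a random set $a\subset J$ \emph{$\lambda$-negligible} if
\[
\E_a\|\E_{u\sim\pi}\,g(u\cup a)-\E_{u\sim\pi}\,g(u)\|\leq\lambda
\]
for every map $g$ from $2^J$ into the unit ball of a Euclidean space. By Lemma \ref{plant}, a uniformly random singleton is $2t^{-1/2}$-negligible. By the triangle inequality, the union of a $\lambda$-negligible set and an independent $\lambda'$-negligible set is $(\lambda+\lambda')$-negligible.

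\section{Three spread graphs have many triangles}\label{triangles}

Fix a sufficiently small absolute constant $\eps>0$. Until \S\ref{completion}, the constants implied by $O(\cdot)$ do not depend on $\eps$. We assume that $\delta$ is sufficiently small in terms of $\eps$, and set
\begin{gather*}
r=2\lceil L/\eps\rceil,\qquad\theta=\frac1{2r},\qquad\eta=\frac\theta4,\qquad\beta=(\delta/2)^{1/\eta},\\
M=\frac1{\delta\beta},\qquad\tau_0=\delta^{2r},\qquad\gamma=(\tau_0/M)^{4r}.
\end{gather*}
Thus $\gamma$ is much smaller than every other error that we meet in this section.

\begin{definition}
A kernel $a$ on a product of two finite probability spaces is \emph{spread} if $0\leq a\leq M$ and the following three conditions hold.
\begin{enumerate}
\item[(S0)] $\E a\geq1-\eps$.
\item[(S1)] $\E[a(g\otimes h)]\leq(1+\eps)(\E g\,\E h)^{1-\theta}+\gamma$ whenever $0\leq g,h\leq1$.
\item[(S2)] $\E[a\Psi]\leq(2/\delta)\E\Psi+\gamma\|\Psi\|_*$ whenever $\Psi\geq0$.
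\end{enumerate}
\end{definition}

Condition (S2) lets us treat $a$ as though it were bounded by $2/\delta$. That is why moments of order $r$ will be enough, although $\log M$ is much larger than $r$. We bound these moments using the following observation.

\begin{lemma}\label{moment}
Let $K\geq1$ and let $Y$ be a random variable with $0\leq Y\leq M^2$. Suppose that $\PP(Y>\delta^{-2})\leq M^{-2r}$ and that $\PP(Y>K\tau^{-\theta})\leq2\tau$ for all $\tau\in[\tau_0,1]$. Then $\E Y^r\leq6K^r$.
\end{lemma}

\begin{proof}
The decreasing rearrangement of $Y^r$ at $s\in(0,1)$ is always at most $M^{2r}$. It is at most $\delta^{-2r}$ for $s\geq M^{-2r}$, and at most $K^r(s/2)^{-1/2}$ for $s\geq2\tau_0$. Integrating gives $\E Y^r\leq1+2+2\sqrt2K^r$.
\end{proof}

Let $b(x,z)$ be spread, and let $U$ be the set of $x$ with $\E_zb(x,z)\geq1-\sqrt\eps$. If $s=\PP(U^c)$, then (S0), (S1) and the inequality $y^{1-\theta}\leq y+\theta$ give
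\[
1-\eps\leq(1-\sqrt\eps)s+(1+\eps)(1-s+\theta)+\gamma\leq1-s\sqrt\eps+4\eps.
\]
Hence $\PP(U^c)\leq5\sqrt\eps$. Define $b'$ by rescaling each row of $b$ with $x\in U$ to have mean $1$, and replacing the other rows by zero. Then $b'\leq(1+2\sqrt\eps)b\leq2b$. Put
\[
G(x,x')=\E_z\,b'(x,z)b'(x',z).
\]

\begin{lemma}\label{sifting}
We have $\E G^r\leq6K^r$, where $K=(1+2\sqrt\eps)(1+2\eps)(25/\delta)^{1/r}=1+O(\sqrt\eps)$.
\end{lemma}

\begin{proof}
Fix $\tau\in[\tau_0,1]$ and put $\Lambda=(1+2\eps)\tau^{-\theta}$. For a set $E$ of measure $e\geq\tau$, let $P_E(z)=\E(b(x,z)\mid x\in E)$. We first show that
\begin{equation}\label{PE}
\E P_E^r\leq6\Lambda^r.
\end{equation}
Suppose that $\{P_E>\Lambda\tau'^{-\theta}\}$ has measure $s>\tau'$ for some $\tau'\geq\tau_0$. Since $\gamma\leq\eps\tau_0^2$, (S1) gives
\[
\Lambda\tau'^{-\theta}es<(1+2\eps)(es)^{1-\theta}\leq\Lambda\tau'^{-\theta}es,
\]
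a contradiction. If $\{P_E>\delta^{-2}\}$ has measure $s$, then (S2) gives $\delta^{-2}es\leq(2/\delta)es+\gamma$, so $s\leq\gamma/\tau_0\leq M^{-2r}$. Now \eqref{PE} follows from Lemma \ref{moment}.

Next we check the hypotheses of Lemma \ref{moment} for $G$. Clearly $G\leq2M\leq M^2$. For $x'\in U$, let $E=\{x:G(x,x')>\delta^{-2}\}$ and apply (S2) to $\Psi=1_E\otimes b'(x',\cdot)$. This gives $\delta^{-2}\PP(E)\leq(4/\delta)\PP(E)+4M\gamma$, so $\PP(E)\leq M^{-2r}$. For $x'\notin U$ we have $G(\cdot,x')=0$.

For the remaining hypothesis, let $E(x')=\{x:G(x,x')>K\tau^{-\theta}\}$, and let $B\subset U$ be the set of $x'$ with $\PP(E(x'))\geq\tau$. Define
\[
P(x',z)=1_B(x')P_{E(x')}(z)=\E_x\,\frac{1_B(x')1_{E(x')}(x)}{\PP(E(x'))}\,b(x,z),
\]
with the value $0$ when $x'\notin B$. The second formula shows that $\|P\|_*\leq M/\tau_0$. If $x'\in B$, then averaging $G(x,x')$ over $x\in E(x')$ gives
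\[
K\tau^{-\theta}\leq(1+2\sqrt\eps)\,\E_z\,b'(x',z)P(x',z).
\]
The row $b'(x',\cdot)$ has mean $1$, so Jensen's inequality yields $(25/\delta)\Lambda^r\leq2\E_z\,b(x',z)P(x',z)^r$. Average over $x'$, apply (S2) to $P^r$, and use \eqref{PE}. We obtain
\[
(25/\delta)\Lambda^r\,\PP(B)\leq(24/\delta)\Lambda^r\,\PP(B)+2\gamma(M/\tau_0)^r.
\]
Hence $\PP(B)\leq\tau_0$, and so $\PP(G>K\tau^{-\theta})\leq\PP(B)+\tau\leq2\tau$.
\end{proof}

\begin{proposition}\label{triangle}
Let $\Omega_1,\Omega_2,\Omega_3$ be finite probability spaces, and let $a$, $b$ and $c$ be spread kernels on $\Omega_1\times\Omega_2$, $\Omega_1\times\Omega_3$ and $\Omega_2\times\Omega_3$. Then $\E\,a(x,y)b(x,z)c(y,z)\geq1/8$.
\end{proposition}

\begin{proof}
With $U$, $b'$ and $G$ as above, put $b_0(x,z)=b'(x,z)-1_U(x)$ and
\[
G_b(x,x')=\E_z\,b_0(x,z)b_0(x',z)=G(x,x')-1_U(x)1_U(x').
\]
Every moment of $G_b$ is non-negative, since $\E G_b^j=\E_{z_1,\dots,z_j}(\E_x\prod_ib_0(x,z_i))^2$. Choose an even integer $\ell$ between $\sqrt\eps\,r$ and $2\sqrt\eps\,r$, and note that $\ell\geq L$. The kernel $1+G_b$ equals $G$ on $U\times U$ and $1$ elsewhere. Therefore
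\[
(r/\ell)^\ell\,\E G_b^\ell\leq\binom r\ell\E G_b^\ell\leq\E(1+G_b)^r\leq7K^r.
\]
Since $K^{r/\ell}=O(1)$, this gives $\E G_b^\ell\leq O(\sqrt\eps)^\ell$.

Define $U'$, $c'$, $c_0$ and $G_c$ from $c$ in the same way, and let $w(x,y)=\E_z\,b_0(x,z)c_0(y,z)$. Then
\[
\E_z\,b'(x,z)c'(y,z)=1_U(x)1_{U'}(y)+w(x,y).
\]
Expanding $w^\ell$ and applying Cauchy--Schwarz in $z_1,\dots,z_\ell$ gives
$\E w^\ell\leq(\E G_b^\ell\,\E G_c^\ell)^{1/2}\leq O(\sqrt\eps)^\ell$.
We have $w^\ell\geq0$ and $\|w\|_*\leq4M^2$. So (S2) and the bound $\ell\geq L$ imply that $\E[aw^\ell]\leq O(\sqrt\eps)^\ell$. Since $\E a\leq2$, H\"older's inequality gives $\E[a|w|]=O(\sqrt\eps)$.

On the other hand, $U^c$ and $U'^c$ have measure at most $5\sqrt\eps$. So (S0) and (S1) give $\E[a(1_U\otimes1_{U'})]\geq1-O(\eps^{1/4})$. Hence $\E\,ab'c'\geq1/2$, and the result follows because $b'c'\leq4bc$.
\end{proof}

\section{A convolution is almost constant on large subspaces}

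Let $\mu$ be a product measure on $[3]^n$. A \emph{$3$-convolution} is a function of the form $\psi=\mu(\Psi(X_1,X_2)\mid X_3)$, where $\Psi$ is a kernel on $2^{[n]}\times2^{[n]}$ with $\|\Psi\|_*\leq1$. We define $1$- and $2$-convolutions by permuting the letters. A \emph{$(d,\xi)$-cover} of a measure $\mu$ is a random $d$-dimensional subspace $V$ such that $\E\mu_V$ is within $\xi$ of $\mu$. The aim of this section is to prove the following.

\begin{proposition}\label{periodic}
Let $\xi>0$ be sufficiently small, let $d\geq\xi^{-3}$ be an integer, and let $\mu$ be a product measure on $[3]^n$ of width at least $d^{\xi^{-13}}$. For every convolution $\psi$ there is a $(d,\xi)$-cover $V$ of $\mu$ such that
\[
\E\,\mu_V\big(|\psi-\mu_V(\psi)|\big)\leq\xi.
\]
\end{proposition}

In an abelian group one would prove this by passing to a Bohr set on which the large Fourier coefficients are nearly trivial. Here we use the large eigenvalues of an operator instead.

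\subsection{Finding almost periods}

Let $J$ be a pool and let $h:2^J\to[-1,1]$. For $a\subset J$, let $H_a$ be the self-adjoint operator on $L^2(\pi)$ with kernel $H_a(u,v)=h(u\cup a\cup v)$, and let $H=H_\emptyset$. We write $\|\cdot\|$ for the Hilbert--Schmidt norm, so $\|H_a\|\leq1$.

\begin{lemma}\label{recurrence}
Let $0<\sigma\leq1/2$, let $d\geq1/\sigma$ be an integer, and let $N=\lceil(3d/\sigma)^{2/\sigma^4}\rceil$. Suppose that the pool has parameter $t=N^{10}$, and let $e_1,\dots,e_N$ be independent uniform elements of $J$. Then one can choose a non-empty set $W\subset\{e_1,\dots,e_N\}$, as a function of this sequence, with the following property. If $a$ is the union of a fixed number, at most $d$, of independent copies of $W$, then $a$ is $N^{-1}$-negligible and $\E\|H_a-H\|_\op\leq4\sigma$.
\end{lemma}

\begin{proof}
For $0\leq i\leq j\leq N$, the set $a_{ij}=\{e_{i+1},\dots,e_j\}$ is $2N^{-4}$-negligible. We shall take $W$ to be one of the at most $N^2$ sets $a_{ij}$ with $i<j$. However the choice is made, $W$ is $2N^{-2}$-negligible, as we see by summing over the possibilities. So the set $a$ in the statement is $N^{-1}$-negligible.

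Let $\Pi$ and $\Pi'$ be the spectral projections of $H^2$ for the eigenvalues that are at least $\sigma^2$ and at least $\sigma^2/2$, respectively. Their ranks are at most $\sigma^{-2}$ and $2\sigma^{-2}$. For sets $a,b\subset J$ define
\begin{gather*}
\rho(b)=\|(H_b-H)\Pi\|,\qquad\Gamma(a)=\|H_a^2-H^2\|,\\
\Delta(a,b)=\big|\|(H_{a\cup b}-H_a)\Pi\|^2-\rho(b)^2\big|.
\end{gather*}
If $a$ is $\lambda$-negligible and independent of $b$, then
\begin{equation}\label{errors}
\E\Gamma(a)\leq\lambda\qquad\text{and}\qquad\E\Delta(a,b)\leq4\lambda.
\end{equation}
To see this, write $h_u=h(u\cup\cdot)\in L^2(\pi)$. The kernel of $H_a^2$ is $\E_u\,h_{u\cup a}\otimes h_{u\cup a}$, which gives the first bound. For the second, $\|(H_{a\cup b}-H_a)\Pi\|^2=\E_u\,g(u\cup a)$, where $g(u)=\|\Pi(h_{u\cup b}-h_u)\|_2^2\leq4$.

Since $H_a$ commutes with $H_a^2$, the commutator of $H^2$ and $H_a$ has norm at most $2\Gamma(a)$. In an eigenbasis of $H^2$, each entry of this commutator is the corresponding entry of $H_a$ multiplied by a difference of eigenvalues. It follows that
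\[
\|(I-\Pi')H_a\Pi\|\leq4\sigma^{-2}\Gamma(a).
\]

The $N+1$ operators $\Pi'H_{a_{0i}}\Pi$ lie in the unit ball of a Euclidean space of dimension at most $2\sigma^{-4}$. By the usual volume bound, there are $i<j$ for which two of them are at distance at most $\sigma/d$. Set $W=a_{ij}$. Since $a_{0j}=a_{0i}\cup a_{ij}$, we have
\[
\rho(W)\leq\frac\sigma d+8\sigma^{-2}\max_i\Gamma(a_{0i})+\max_{i<j}\Delta(a_{0i},a_{ij})^{1/2}.
\]
For fixed $i$ and $j$ the sets $a_{0i}$ and $a_{ij}$ are independent. Bounding each maximum by a sum and using \eqref{errors}, we get
\[
\E\rho(W)\leq\sigma/d+8\sigma^{-2}N^{-1}+2N^{-1/2}.
\]

We always have $\rho(a\cup b)\leq\rho(a)+\rho(b)+\Delta(a,b)^{1/2}$. Adding the copies of $W$ one at a time therefore gives
\[
\E\rho(a)\leq\sigma+d(8\sigma^{-2}N^{-1}+4N^{-1/2}).
\]
Finally, $\|H(I-\Pi)\|_\op\leq\sigma$ and $\|H_a(I-\Pi)\|_\op^2\leq\sigma^2+\Gamma(a)$. Hence
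\[
\E\|H_a-H\|_\op\leq3\sigma+13d\sigma^{-2}N^{-1/2}\leq4\sigma.\qedhere
\]
\end{proof}

The small eigenvalues are dealt with only once, in the last step. The errors that accumulate over the $d$ copies of $W$ come from a space whose dimension does not depend on $d$. This is why $N$ is only a power of $d$.

\subsection{Proof of Proposition \ref{periodic}}

We may assume that $\psi=\mu(\Psi\mid X_3)$. Put $\sigma=\xi^3$ and take $N$ and $t$ as in Lemma \ref{recurrence}. Then $N\leq d^{6/\sigma^4}$, so the width of $\mu$ is at least $t^8$.

Choose a uniformly random set $J\subset[n]$ of size $t^3$. Choose a word $y$ on the other coordinates according to $\mu$, and let $Z=X_3(y)$. For $u,v\subset J$, let $x(u,v)$ be the point that equals $y$ outside $J$, is $1$ on $u$, is $2$ on $v\setminus u$, and is $3$ on the rest of $J$. From now on $u$ and $v$ are independent samples from $\pi$. By Lemma \ref{plant}, the distribution of $x(u,v)$ is within $2/t$ of $\mu$. Define
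\[
h(u)=\psi(Z\cup(J\setminus u)),\qquad K(u,v)=\E\big(\Psi(X_1(y)\cup u,X_2(y)\cup v)\bigm|J,Z\big).
\]
Both functions depend only on $J$ and $Z$, and $\|K\|_*\leq1$. Also $\psi(x(u,v))=h(u\cup v)=H(u,v)$.

We claim that
\begin{equation}\label{hankel}
\E|H(u,v)-K(u,v)|=O(1/t).
\end{equation}
Except with probability $1/t$, the sets $u$ and $v$ are disjoint. Condition on this, on their sizes, and on the set $Z^*=X_3(x(u,v))$. By symmetry, $(u,v)$ is then uniform among the disjoint pairs of subsets of $[n]\setminus Z^*$ of those sizes. Moreover,
\[
H(u,v)=\mu(\Psi\mid X_3=Z^*),\qquad K(u,v)=\mu(\Psi\mid X_3=Z^*,\ u\subset X_1,\ v\subset X_2).
\]
The measure $\mu(\cdot\mid X_3=Z^*)$ is a product measure on $\{1,2\}^{[n]\setminus Z^*}$. By Chebyshev's inequality, $n-|Z^*|\geq n(p_1+p_2)/2$ except with probability $O(t^{-8})$, and in that case this measure has width at least $t^8/2$. So \eqref{hankel} follows from Lemma \ref{plant}.

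Given $J$ and $Z$, apply Lemma \ref{recurrence} to $h$. Let $W_1,\dots,W_d$ be independent copies of $W$, which are also independent of $u$, $v$ and the rest of $y$. They lie among $dN$ independent uniform elements of $J$. So the sets $u,v,W_1,\dots,W_d$ are pairwise disjoint except with probability at most
\[
1/t+2dN/t^2+(dN)^2/t^3=O(1/N).
\]
When they are disjoint, let $V$ be the subspace that has wildcard sets $W_1,\dots,W_d$ and agrees with $x(u,v)$ elsewhere. Otherwise let $V$ be any $d$-dimensional subspace.

Choose $z\in[3]^d$ uniformly and put $a_j=\bigcup_{i:z_i=j}W_i$. In the disjoint case, the point of $V$ corresponding to $z$ is $x(u\cup a_1,v\cup a_2)$. Given $J$, $y$ and $z$, the sets $u\cup a_1$ and $v\cup a_2$ are independent, and by negligibility the distribution of each is within $1/N$ of $\pi$. Thus $\E\mu_V$ is within $O(1/N)\leq\xi$ of $\mu$.

The value of $\psi$ at this point is $H_a(u,v)$, where $a=a_1\cup a_2$. Comparing it with the constant $H(u,v)$, we see that the expected variance of $\psi$ on $V$ is at most $\E\|H_a-H\|^2+O(1/N)$. Now
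\[
\|H_a-H\|^2=(\|H_a\|^2-\|H\|^2)-2\langle H_a-H,K\rangle-2\langle H_a-H,H-K\rangle.
\]
The first term has expectation at most $1/N$, by negligibility. The second is at most $2\|H_a-H\|_\op$, since $\|K\|_*\leq1$, so it has expectation at most $8\sigma$. The third has expectation $O(1/t)$, by \eqref{hankel}. The expected variance is therefore $O(\sigma)\leq\xi^2$, and Cauchy--Schwarz completes the proof. \qed

\section{An extremal frame gives a spread graph on each face}\label{frames}

We keep the parameters of \S\ref{triangles}, and also set
\[
\omega=\eps^3,\qquad\kappa=\omega^2\eta,\qquad\xi=\gamma^8.
\]
Throughout this section $d\geq\xi^{-3}$ is a fixed integer and $t=\lceil d^{\xi^{-13}}\rceil$.

\subsection{Extremal frames are evenly distributed}

A \emph{frame} on $[3]^n$ is a triple $f=(f_1,f_2,f_3)$, where $f_j$ is a $j$-function with values in $[0,1]$. We write $F=f_1f_2f_3$ and
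\[
\N_\mu(f)=\mu(F)^{1-4\eta}\mu(f_1)^\eta\mu(f_2)^\eta\mu(f_3)^\eta.
\]
Since $F\leq f_j$, we have $\mu(F)\leq\mu(F)^{1-\eta}\leq\N_\mu(f)\leq1$.

Let $\delta\leq\Phi\leq1$. We say that $A\subset[3]^n$ is \emph{$\Phi$-bounded} if $\mu_V(AF)\leq\Phi\N_{\mu_V}(f)$ for every $d$-dimensional subspace $V$ and every frame $f$. The restriction of such a set to a subspace is again $\Phi$-bounded. For the rest of this section $A$ is $\Phi$-bounded.

Call a measure \emph{admissible} if it has a $(d,\xi)$-cover. The uniform measure on a $d$-dimensional subspace is admissible. So is every product measure of width at least $t$, by Proposition \ref{periodic} with $\psi=0$.

\begin{lemma}\label{bounded}
If $\mu$ is admissible, then $\mu(AF)\leq\Phi\N_\mu(f)+2\sqrt\xi$ for every frame $f$.
\end{lemma}

\begin{proof}
We may assume that $\mu(F)\geq\sqrt\xi$. Let $V$ be a cover and let $\bar\mu=\E\mu_V$. Replacing $\mu$ by $\bar\mu$ multiplies each of the four means in $\N_\mu(f)$ by at most $1+\sqrt\xi$. By H\"older's inequality,
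\[
\mu(AF)-\xi\leq\Phi\,\E\N_{\mu_V}(f)\leq\Phi\N_{\bar\mu}(f)\leq(1+\sqrt\xi)\Phi\N_\mu(f).\qedhere
\]
\end{proof}

For $\kappa'\leq1/2$, say that $f$ is \emph{$\kappa'$-extremal} for $\mu$ if $\mu(F)>0$ and $\mu(AF)\geq(1-\kappa')\Phi\N_\mu(f)$. In that case $\mu(F)\geq(\delta/2)\mu(F)^{1-\eta}$, and therefore
\begin{equation}\label{large}
\mu(f_j)\geq\mu(F)\geq\beta,\qquad\Phi\N_\mu(f)\geq\delta\mu(F)\geq1/M.
\end{equation}

\begin{lemma}\label{stable}
Let $\kappa\leq\kappa'\leq80\kappa$ and let $f$ be $\kappa'$-extremal for $\mu$. Let $\nu$ be a random admissible measure such that $\E\nu$ is within $\xi$ of $\mu$. Then

(i) $\E|\nu(G)-\mu(G)|=O(\omega)\mu(G)$ for each $G\in\{F,f_1,f_2,f_3\}$;

(ii) with probability at least $4/5$, the frame $f$ is $80\kappa'$-extremal for $\nu$.
\end{lemma}

\begin{proof}
Put $R_0=\nu(F)/\mu(F)$ and $R_j=\nu(f_j)/\mu(f_j)$, and let
\[
R=\frac{\N_\nu(f)}{\N_\mu(f)}=R_0^{1-4\eta}(R_1R_2R_3)^\eta,\qquad S=\frac{\nu(AF)}{\Phi\N_\mu(f)}.
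\]
We have $2M\sqrt\xi\leq\kappa$. So \eqref{large} and Lemma \ref{bounded} give
\[
\E R_i\leq1+\kappa',\qquad\E S\geq1-2\kappa',\qquad S\leq R+\kappa'.
\]
Fix $i\in\{0,1,2,3\}$, write one factor $R_i^\eta$ of $R$ as $(\sqrt{R_i})^{2\eta}$, and apply the weighted AM--GM inequality. This gives
\[
R\leq(1-4\eta)R_0+\eta(R_1+R_2+R_3+1)-\eta(\sqrt{R_i}-1)^2.
\]
Taking expectations, we get $1-3\kappa'\leq\E R\leq1+\kappa'-\eta\,\E(\sqrt{R_i}-1)^2$. Thus $\E(\sqrt{R_i}-1)^2=O(\omega^2)$, and (i) follows from Cauchy--Schwarz.

The non-negative variable $R+\kappa'-S$ has mean at most $4\kappa'$. So with probability at least $9/10$ we have $S\geq R-40\kappa'$. By (i), with probability at least $9/10$ all four $R_i$ are at least $1/2$, and then $R\geq1/2$. When both events occur, $S\geq(1-80\kappa')R$, which proves (ii).
\end{proof}

\subsection{An extremal frame does not correlate with convolutions}

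For the rest of this section the cube is $[3]^J$, where $J$ is a pool with parameter $t$. We let $\nu$ be the third face measure, and we assume that $f$ is $80\kappa$-extremal for $\nu$. Convolutions are taken with respect to $\nu$, and $m_j=\nu(f_j)$.

\begin{lemma}\label{decor}
Let $G\in\{F,f_1,f_2,f_3\}$, let $\psi$ be a convolution, and let $\chi:\mathbb R\to[0,1]$ have Lipschitz constant at most $\gamma^{-3}$. Then
\[
\nu(G\chi(\psi))=\nu(G)\big(\nu(\chi(\psi))+O(\omega)\big).
\]
\end{lemma}

\begin{proof}
Take the cover $V$ given by Proposition \ref{periodic}, and put $c_V=\chi(\mu_V(\psi))$. Up to errors of at most $\xi+\gamma^{-3}\xi\leq\omega\beta$, we have $\nu(G\chi(\psi))=\E c_V\mu_V(G)$ and $\nu(\chi(\psi))=\E c_V$. Now apply Lemma \ref{stable}(i) to the random measure $\mu_V$, and recall that $\nu(G)\geq\beta$.
\end{proof}

\begin{lemma}\label{product}
Let $\zeta=\nu(f_1f_2\mid X_3)/(m_1m_2)$. Then
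\[
m_1m_2m_3\leq(1+O(\omega))\nu(F)\qquad\text{and}\qquad m_1m_2\,\nu(f_3(\zeta-1)_+)=O(\omega)\nu(F).
\]
\end{lemma}

\begin{proof}
Let $B$ be a $3$-function with values in $[0,1]$. The $1$-convolution $\psi=\nu(f_2B\mid X_1)$ lies between $0$ and $\nu(f_2\mid X_1)$. By \eqref{indep}, the latter function is within $4/t$ of $m_2$ in $L^1(\nu)$. Hence $\psi$ is within $4/t$ of $m_2\min(1,\psi/m_2)$ in $L^1(\nu)$, and Lemma \ref{decor} gives
\[
\nu(f_1f_2B)=\nu(f_1\psi)=m_1\nu(\psi)+O(\omega)m_1m_2.
\]
Applying Lemma \ref{decor} to the $2$-convolution $\nu(B\mid X_2)$ gives
\[
\nu(\psi)=\nu(f_2B)=m_2(\nu(B)+O(\omega)).
\]
Thus $\nu(\zeta B)=\nu(B)+O(\omega)$ for every such $B$, which means that $\nu(|\zeta-1|)=O(\omega)$.

Now $m_1m_2\zeta$ is a $3$-convolution and $m_1m_2\geq\beta^2\geq\gamma^3$. So Lemma \ref{decor} applies to any $1$-Lipschitz function of $\zeta$ with values in $[0,1]$. The function $\min(1,\zeta)$ gives
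\[
\nu(F)=m_1m_2\,\nu(f_3\zeta)\geq m_1m_2\,\nu(f_3\min(1,\zeta))\geq(1-O(\omega))m_1m_2m_3.
\]
The function $\chi(\zeta)=1-1/\max(1,\zeta)$ is at most $(\zeta-1)_+$, so it gives
\[
m_1m_2\,\nu(f_3(\zeta-1)_+)=\nu(F\chi(\zeta))=O(\omega)\nu(F).\qedhere
\]
\end{proof}

The errors so far have been of relative size $\omega$, whereas a spread kernel is allowed errors of size only $\gamma$. We close this gap by discarding a small part of $f_3$.

\begin{lemma}\label{clean}
There is a $3$-function $f_3'$ with $0\leq f_3'\leq f_3$ such that
\[
\nu(f_1f_2(f_3-f_3'))=O(\omega)\nu(F),
\]
and such that $\nu(f_3'\psi)\leq m_3\nu(\psi)+\gamma^3$ for every non-negative $3$-convolution $\psi$.
\end{lemma}

\begin{proof}
Let $g$ range over the $3$-functions with $0\leq g\leq f_3$, and let $\psi$ range over the non-negative $3$-convolutions. Both sets are compact and convex, and
\[
\Lambda(g,\psi)=\nu(f_3-g)+\gamma^{-3}\big(\nu(g\psi)-m_3\nu(\psi)\big)
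\]
is affine in each variable. Given $\psi$, let $g$ equal $f_3$ where $\psi\leq\gamma^3$ and $0$ elsewhere. By Lemma \ref{decor},
\[
\Lambda(g,\psi)=\nu\big(f_3\min(1,\gamma^{-3}\psi)\big)-m_3\nu(\gamma^{-3}\psi)\leq O(\omega)m_3.
\]
By the minimax theorem there is a single $g=f_3'$ for which $\Lambda(f_3',\psi)\leq O(\omega)m_3\leq1$ for all $\psi$. This gives the second assertion. Taking $\psi=0$ gives $\nu(f_3-f_3')=O(\omega)m_3$. The first assertion now follows from Lemma \ref{product}, because
\[
\nu(f_1f_2(f_3-f_3'))=m_1m_2\,\nu(\zeta(f_3-f_3'))\leq m_1m_2\big(\nu(f_3-f_3')+\nu(f_3(\zeta-1)_+)\big).\qedhere
\]
\end{proof}

\subsection{The graph on a face}

For $j=1,2$, let $\pi_j$ be the probability measure $f_j\pi/m_j$ on $2^J$. For disjoint $u,v\subset J$, let $x(u,v)\in[3]^J$ be the point with $X_1=u$ and $X_2=v$.

\begin{proposition}\label{face}
There is a spread kernel $a$ on $(2^J,\pi_1)\times(2^J,\pi_2)$ such that $a(u,v)>0$ only if $u$ and $v$ are disjoint and $x(u,v)\in A$.
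\end{proposition}

\begin{proof}
Let $Q=\Phi\N_\nu(f)$. Define $a(u,v)=m_1m_2Q^{-1}(Af_3')(x(u,v))$ if $u$ and $v$ are disjoint, and $a(u,v)=0$ otherwise. By \eqref{large} we have $0\leq a\leq M$. Expectations below are taken with respect to $\pi_1\times\pi_2$.

Let $\Psi\geq0$ be a kernel with $\|\Psi\|_*\leq1$. By \eqref{indep},
\begin{equation}\label{transfer}
\E[a\Psi]=Q^{-1}\nu(Af_1f_2f_3'\Psi)+O(M/t),
\end{equation}
and $\nu(f_1f_2\Psi)\leq m_1m_2\E\Psi+2/t$. The function $\nu(f_1f_2\Psi\mid X_3)$ is a non-negative $3$-convolution. So Lemmas \ref{clean} and \ref{product} give
\begin{equation}\label{upper}
\nu(f_1f_2f_3'\Psi)\leq(1+O(\omega))\nu(F)\,\E\Psi+2\gamma^3.
\end{equation}
In what follows we use the bounds $M\leq\gamma^{-1/4}$ and $1/t\leq\xi=\gamma^8$ to absorb the error terms.

Since $Q\geq\delta\nu(F)$, condition (S2) follows from \eqref{transfer}, \eqref{upper} and homogeneity.

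For (S1), apply Lemma \ref{bounded} to the frame $(f_1g,f_2h,f_3')$, whose three functions have means at most $m_1$, $m_2$ and $m_3$. Using \eqref{upper} with $\Psi=g\otimes h$, and recalling that $4\eta=\theta$, we get
\[
\nu(Af_1f_2f_3'\,(g\otimes h))\leq(1+O(\omega))Q(\E g\,\E h)^{1-\theta}+(2\gamma^3)^{1/2}+2\sqrt\xi.
\]
Together with \eqref{transfer}, this gives (S1).

For (S0), apply Lemma \ref{bounded} to the frame $(f_1,f_2,f_3-f_3')$. By Lemma \ref{clean},
\[
\nu(Af_1f_2(f_3-f_3'))\leq O(\sqrt\omega)Q+2\sqrt\xi.
\]
Since $\nu(AF)\geq(1-80\kappa)Q$, we deduce from \eqref{transfer} that $\E a\geq1-O(\sqrt\omega)\geq1-\eps$.
\end{proof}

\section{Completing the proof}\label{completion}

The constant $\eps$ is now fixed, and implied constants may depend on it. Thus
\[
1/\kappa=O(L),\qquad\log M=O(L^2),\qquad\log(1/\xi)=O(L^3).
\]

\subsection{Finding many lines with the same wildcard set}

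The preceding sections give more than a single line, and we shall use the extra information to find subspaces.

\begin{proposition}\label{popular}
There is an absolute constant $C$ with the following property. Let $0<\delta\leq1$, let $s\geq2$ be an integer, and let $n\geq s^{\exp(CL^5)}$. Let $A\subset[3]^n$ have density at least $\delta$. Then there are a subspace of dimension $s+1$, identified with $[3]^s\times[3]$, and a set $A'\subset[3]^s$ of density at least $2\exp(-CL^2)$, such that $A'\times[3]\subset A$.
\end{proposition}

\begin{proof}
By adjusting $C$ we may assume that $\delta$ is small. Let $I=\lceil L/\kappa\rceil=O(L^2)$, and define
\[
d_0=\lceil s\xi^{-3}\rceil,\qquad d_{i+1}=\lceil d_i^{\xi^{-13}}\rceil^9\leq d_i^{\xi^{-14}}.
\]
Then $\log d_I\leq\xi^{-14I}\log d_0\leq\exp(O(L^5))\log s$. So we may assume that $n\geq d_I$.

Let $\Phi_i$ be the supremum of $\mu_V(AF)/\N_{\mu_V}(f)$ over all $d_i$-dimensional subspaces $V$ and all frames with $\mu_V(F)>0$. Then $\Phi_i\leq1$. Taking $f_1=f_2=f_3=1$ and averaging shows that $\Phi_i\geq\delta$. Since $(1-\kappa)^I<\delta$, there is some $i<I$ with $\Phi_{i+1}>(1-\kappa)\Phi_i$.

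Put $d=d_i$, $\Phi=\Phi_i$ and $t=\lceil d^{\xi^{-13}}\rceil$, so that $d_{i+1}=t^9$. After passing to a subspace of dimension $d_{i+1}$, we may assume that $n=t^9$, that $A$ is $\Phi$-bounded, and that some frame $f$ is $\kappa$-extremal for the uniform measure $\mu$.

Choose uniformly at random a set $J\subset[n]$ of size $t^3$, a coordinate $e\notin J$, and a word $y$ on the remaining coordinates. For $j\in[3]$, let $\nu_j$ be the $j$th face measure on the copy of $[3]^J$ that consists of the points that extend $y$ and have $x_e=j$. Each $\nu_j$ is admissible, and $\E\nu_j$ is within $\xi$ of $\mu$ by Lemma \ref{plant}. By Lemma \ref{stable}(ii), we can fix $J$, $e$ and $y$ so that $f$ is $80\kappa$-extremal for all three of the $\nu_j$.

On each of the two faces other than the $j$th, $f_j$ restricts to the same function $u\mapsto f_j(X_j(y)\cup u)$ of $u\subset J$. Let $\pi_j$ be the probability measure obtained by weighting $\pi$ by this function. By \eqref{large} we have $\pi_j\leq M\pi$. Applying Proposition \ref{face} on each face, with the letters permuted, we obtain a spread kernel on each pair of the spaces $(2^J,\pi_j)$.

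Call a triple $(u_1,u_2,u_3)$ \emph{good} if all three kernels are positive on it. The sets in a good triple are pairwise disjoint. Consider the line that extends $y$, takes the value $j$ on $u_j$, and has the non-empty wildcard set
\[
\{e\}\cup\big(J\setminus(u_1\cup u_2\cup u_3)\big).
\]
Its $j$th point is the point of the $j$th face determined by the two sets other than $u_j$. So the line lies in $A$.

By Proposition \ref{triangle}, three independent samples from $\pi$ form a good triple with probability at least $M^{-6}/8$. By Chebyshev's inequality, their union has fewer than $t/2$ elements with probability at most $4/t$. Hence there is a set $U$ with $|U|\geq t/2\geq s$ such that the triple is good with probability at least $M^{-7}$, conditional on its being a partition of $U$. Under this conditioning it is a uniformly random point of $[3]^U$, and the wildcard set of its line is always $\{e\}\cup(J\setminus U)$.

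Finally, by averaging we can fix all but $s$ of the coordinates in $U$ without decreasing the density of good triples. Since $M^{-7}=\exp(-O(L^2))$, this proves the result.
\end{proof}

\subsection{Bounds for three letters}

If the set $A'$ in Proposition \ref{popular} contains a subspace $V$ of dimension $d-1$, then $A$ contains the $d$-dimensional subspace $V\times[3]$. So to prove Theorem \ref{multi} we apply the proposition $d$ times.

We may assume that $C\geq4$. The $i$th application is to a set of density at least $2e^{-L_i}$, where $L_1=L$ and $L_{i+1}=CL_i^2$. Thus $CL_i=(CL)^{2^{i-1}}$. Allowing for rounding, the $i$th application raises the dimension required to a power of at most $\exp(2CL_i^5)$, and in the last application we can take $s=2$. It is therefore enough that $\log\log n$ should be at least
\[
2C\sum_{i=1}^dL_i^5\leq4CL_d^5\leq(CL)^{5\cdot2^{d-1}}.
\]
This proves Theorem \ref{multi}. The case $d=1$ is Theorem \ref{main}.

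\subsection{Bounds for four letters}

A subset of $[4]^n$ is \emph{$j4$-insensitive} if membership of it is unaffected by changing coordinates from $j$ to $4$ or from $4$ to $j$. Call a set \emph{simple} if it has the form $D_1\cap D_2\cap D_3$, where each $D_j$ is $j4$-insensitive. We quote the two halves of Polymath's inductive step for $k=4$, with their bounds weakened for convenience.

\begin{lemma}[{\cite[Theorem 3.8, Corollary 6.7 and Lemma 7.6]{Pol}}]\label{pol1}
There is an absolute constant $C$ with the following property. Let $\alpha=\exp(-C\delta^{-1}\DHJ(3,\delta/32))$, let $s\geq1$, and let $n\geq(s/\alpha)^C$. Suppose that $A\subset[4]^n$ has density $\delta'\geq\delta$ and contains no line. Then there are a subspace $W$ of dimension at least $s$ and a simple subset $D$ of $W$ such that $\mu_W(D)\geq\alpha$ and $\mu_W(A\cap D)\geq(\delta'+\alpha)\mu_W(D)$.
\end{lemma}

\begin{lemma}[{\cite[Lemma 8.2]{Pol}}]\label{pol2}
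There is an absolute constant $C$ with the following property. Let $0<\lambda\leq1$ and put $\phi(d)=\lceil\exp\exp(C\MDHJ(3,d,\lambda)+C/\lambda)\rceil$. If $n\geq\phi(\phi(\phi(d)))$, then every simple subset of $[4]^n$ is a disjoint union of $d$-dimensional subspaces and a set of density at most $9\lambda$.
\end{lemma}

Apply Lemma \ref{pol1}, and then Lemma \ref{pol2} inside $W$ with $\lambda=\alpha^2/18$. The leftover set has measure at most $(\alpha/2)\mu_W(D)$. So $A$ has density at least $\delta'+\alpha/2$ on some $d$-dimensional subspace.

By Theorem \ref{multi}, when $d\geq1/\alpha$ the dimension needed for this step is at most a bounded number of exponentials applied to $d$. The step can be carried out at most $2/\alpha$ times, so $\DHJ(4,\delta)\leq T(O(1/\alpha))$. By Theorem \ref{main}, $1/\alpha\leq\exp\exp\exp(O(L^5))$. This proves Theorem \ref{four}.

\subsection{Why is the bound not quasipolynomial?}\label{limits}

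The frames in our argument have quasipolynomial density. The extra exponential comes from the sequence $d_0,\dots,d_I$, in which each term is a power of the one before. Improving that power would not be enough, since even squaring $I$ times gives a doubly exponential function of $L$.

For corners, this loss is avoided in \cite{JLLOS} by using Bohr sets of polylogarithmic rank. To do the same here, one would need a version of Proposition \ref{periodic} in which the dimension drops by a factor rather than a power, with something like Bohr sets in place of subspaces. One would also need a way of passing to the faces that is equally economical. We have not obtained either, and whether $\DHJ(3,\delta)\leq\exp(L^{O(1)})$ remains open.

\end{document}
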